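# Optimal inapproximability of monotone circuits, target sets and linear classifiers

Claude

*Autonomous unpublished manuscript*

## Abstract

For every fixed $\varepsilon>0$, it is NP-hard to distinguish monotone circuits of size $N$ that accept an input of weight at most $N^{\varepsilon}$ from those that accept no input of weight below $N^{1-\varepsilon}$. The best previous NP-hardness factor was $N^{o(1)}$. We prove the same gap, which is optimal in the exponent, for Target Set Selection in graphs of maximum degree three and for Min Horn Deletion. We also prove it for minimizing the training errors, or the number of features, of a halfspace or decision list. The reductions are deterministic and do not use the PCP theorem.

## 1. Introduction

Say that a minimization problem with size parameter $N$ has a **full gap** if, for every fixed $\varepsilon\in(0,1/2)$, it is NP-hard under deterministic many-one reductions to distinguish
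$$\mathrm{OPT}\le N^{\varepsilon}\qquad\text{from}\qquad \mathrm{OPT}\ge N^{1-\varepsilon}.$$
Unless P = NP, no polynomial-time algorithm for such a problem can guarantee cost $\mathrm{OPT}^{c}N^{1-\gamma}$, for any constants $c,\gamma>0$. Each problem below has a trivial $O(N)$-approximation, so a full gap determines its approximation exponent.

### 1.1 Results

*Minimum Monotone Satisfying Assignment* (MMSA) [GM, ABMP] asks for the least Hamming weight of an input accepted by a given circuit of AND and OR gates.

**Theorem 1.** MMSA has a full gap, where $N$ is the number of inputs and gates. This holds for circuits of fan-in two and depth $O(\log^2N)$.

In *Target Set Selection* [KKT, Ch], each vertex of an undirected graph has a threshold. It becomes permanently active once at least that many of its neighbours are active. We seek the smallest initially active set that eventually activates every vertex.

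**Theorem 2.** Target Set Selection has a full gap, where $N$ is the number of vertices. This holds under each of the following restrictions:

- (a) the maximum degree is three and all thresholds are 1 or 2;
- (b) all thresholds equal a fixed integer $\rho\ge2$;
- (c) all thresholds are majority thresholds.

*Min Horn Deletion* [KSTW] asks for an assignment that violates the fewest clauses of a Horn formula.

**Theorem 3.** Unweighted Min Horn Deletion with at most three literals per clause has a full gap, where $N$ is the number of clauses.

A *halfspace* labels $x\in\{0,1\}^d$ positive exactly when $\langle w,x\rangle>\theta$. A *decision list* [Ri] is a sequence of rules (literal, label) followed by a default label. The first rule whose literal is true determines the label. By taking geometrically decreasing weights, a list with $s$ rules can be written as a halfspace with at most $s$ nonzero weights.

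**Theorem 4.** For every fixed $\varepsilon\in(0,1/2)$, the following problems are NP-hard. The input is a set of $m$ labelled examples in $\{0,1\}^d$, with $d=\Theta(m)$.

- (a) *Fewest errors.* Each example has at most three ones. Distinguish the case that some decision list makes at most $m^\varepsilon$ errors from the case that every halfspace makes at least $m^{1-\varepsilon}$ errors.
- (b) *Fewest features.* Each example has at most six ones, and the sample is consistent with some decision list. Distinguish the case that a consistent list has at most $m^\varepsilon$ rules from the case that every consistent halfspace has at least $m^{1-\varepsilon}$ nonzero weights.

So both objectives have a full gap, for halfspaces and for decision lists, in terms of either $m$ or $d$.

### 1.2 Best previous results

Here QP denotes quasi-polynomial time and PDS denotes the planted dense subgraph conjecture.

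| Problem | Previous hardness factor | Assumption |
|---|---|---|
| MMSA | $N^{1/(\log\log N)^{O(1)}}$ ([DS] with [DHK]; see [MR]) | P ≠ NP |
| MMSA | $N^{1/3-\varepsilon}$ [CNW] | PDS |
| Target Set Selection | $2^{\log^{1-\varepsilon}N}$ [Ch] | NP ⊄ QP |
| Target Set Selection | $N^{1/2-\varepsilon}$ [CNW] | PDS |
| Min Horn Deletion | $2^{\log^{1-\varepsilon}N}$ [KSTW] | NP ⊄ QP |
| Halfspaces, errors or features | $2^{\log^{1-\varepsilon}d}$ [ABSS, AK] | NP ⊄ QP |
| Shortest decision list | $2^{\log^{1-\varepsilon}d}$ [HJLT] | NP ⊄ QP |

Later PCPs weaken some of these assumptions, but the factors they give remain subpolynomial. Our factor is $N^{1-\varepsilon}$ in every row, assuming only P ≠ NP. It exceeds even the bounds known under PDS.

For MMSA, Chlamtáč, Makarychev and Vakilian [CMV] give sublinear approximations at each fixed depth and sketch an $N^{1-\varepsilon}$ integrality gap. Umans [Um] proved polynomial hardness for a different problem, in which the circuit need not be monotone and is only promised to accept a monotone set. See [GLRZ] for a 2026 account.

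Hardness for halfspaces with error rates $\varepsilon$ versus $1/2-\varepsilon$, as in [FGRW], is incomparable with Theorem 4(a).

In 2026, algebraic reductions gave polynomial hardness factors for code and lattice problems, including $n^{1-\varepsilon}$ for binary nearest codeword; see [X1, X2] and their references. Those results concern linear *equations*. Versions over the reals transfer to general halfspaces by classical reductions [ABSS, AK], and we claim no priority for such consequences. We know of no such transfer that gives Theorems 1–3, or Theorem 4 with a decision list in the good case.

### 1.3 Method

We start from an idea of Manurangsi and Reichman [MR]. To prove hardness of training a ReLU, they simulate a monotone circuit by one-sided constraints:
$$w_g\le w_a+w_b\quad\text{for }g=a\vee b,\qquad\qquad w_g\le w_a,\ \ w_g\le w_b\quad\text{for }g=a\wedge b.\tag{1}$$
A separation of scales absorbs small errors in these constraints. (A related reduction to linear inequalities appears in parameterized complexity [EGG].) They apply the simulation at depth three, where PCPs supply hardness. But greater depth costs only longer numbers. One may therefore use deep circuits, and for these we can create a gap directly.

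The proof has three steps.

1. We show that, on sparse inputs, a monotone circuit can carry out a divide-and-conquer list recovery of a Parvaresh–Vardy code [PV, GUV] and test the surviving messages against a 3-CNF formula. It stores a set of long messages by recording only *pairs* of short hash values. This is the main new step. It uses a conjunction over a perfect hash family, a device from Marx's parameterized reduction [Ma].
2. We place copies of this circuit on the lines of a grid. The gap becomes almost linear in the total size and survives the corruption of many gates. The analysis uses the polynomial argument for line percolation from [BBLN].
3. We express the resulting circuit by one-sided constraints in the manner of (1).

## 2. Conventions

Circuits have no constants, and every gate has two predecessors. The predecessors may coincide. Such a gate is regarded as an AND gate and is said to *copy* its predecessor. A *node* is an input or a gate, and size is the number of nodes. We identify a Boolean vector with its support.

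A set of nodes is **closed** if it contains every OR gate that has a predecessor in the set, and every AND gate that has both predecessors in the set.

A **certificate** for a node $o$ is a set $\Gamma\ni o$ of nodes in which every OR gate has a predecessor in $\Gamma$, and every AND gate has both predecessors in $\Gamma$. Setting the inputs in $\Gamma$ to 1 makes $o$ equal to 1.

We reduce from 3-SAT. By adding unused variables, assume that the formula $\varphi$ has $n=2\cdot3^{i}$ variables for some $i$, that it has at most $n$ clauses, and that $n$ exceeds any required constant.

Given $\varepsilon$, fix an integer $r\ge4/\varepsilon$, and put $\delta=1/r$ and $t=100r$. Let $B$ be the least power of two with $B\ge rn$. Define
$$h=B^{r-1},\qquad q=B^r,\qquad D=q^r,\qquad K=h^r=D/q,\qquad k=q^2,\qquad M=D^t.$$
All of these are polynomial in $n$. They satisfy $k<K$ and $q\ge2t$, and
$$k^t=M^{2\delta},\qquad K^t=M^{1-\delta},\qquad D^{100}=M^\delta .$$

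Each final reduction will produce an instance whose size parameter $N$ and optimum satisfy
$$M\le N=O(M^{1+\delta}),\qquad
\mathrm{OPT}=\begin{cases}O(M^{3\delta})&\text{if $\varphi$ is satisfiable,}\\ \Omega(M^{1-2\delta})&\text{otherwise.}\end{cases}\tag{2}$$
This proves a full gap for large $n$, because $N^\varepsilon\ge M^{4\delta}$ and $N^{1-\varepsilon}=O(M^{1-3\delta})$.

## 3. Creating the gap

Let $U=\mathbb F_q^r$, so that $|U|=D$.

**Proposition 5.** One can construct in polynomial time a monotone circuit $C_0$ with inputs indexed by $U$, size at most $D^{50}$ and depth $O(\log^2D)$, such that:

- if $\varphi$ is satisfiable, $C_0$ accepts a set of size at most $k$;
- if $\varphi$ is unsatisfiable, $C_0$ rejects every set of size less than $K$.

### 3.1 A list-recoverable code

The polynomial $E(Y)=Y^n+Y^{n/2}+1$ is irreducible over $\mathbb F_2$ when $n=2\cdot3^i$ [vL, §1.1]. For $x\in\mathbb F_2^n$ and $0\le j<r$, define polynomials over $\mathbb F_2$ by
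$$\pi_x(Y)=\sum_{i=1}^n x_iY^{i-1},\qquad \pi_{x,j}=\pi_x^{\,h^j}\bmod E .$$
For $y\in\mathbb F_q$, put
$$H_y(x)=\bigl(\pi_{x,0}(y),\dots,\pi_{x,r-1}(y)\bigr)\in U.$$
Each $H_y$ is $\mathbb F_2$-linear, because $h$ is a power of two. For $S\subseteq U$, let
$$\mathcal L(S)=\{x\in\mathbb F_2^n: H_y(x)\in S\text{ for all }y\in\mathbb F_q\}.$$

The next lemma and its proof are a simplified form of the expansion theorem in [GUV].

**Lemma 6.** If $|S|<K$, then $|\mathcal L(S)|<K$.

*Proof.* There are $h^r=K>|S|$ monomials in $r$ variables with all individual degrees less than $h$. Hence some nonzero $\mathbb F_q$-linear combination $Q$ of them vanishes on $S$.

Let $x\in\mathcal L(S)$. The polynomial $Q(\pi_{x,0}(Y),\dots,\pi_{x,r-1}(Y))$ vanishes on $\mathbb F_q$ and has degree less than $rhn\le q$. So it is the zero polynomial.

Substitute for $Y$ a root $\omega$ of $E$ in the algebraic closure of $\mathbb F_q$. Since $\pi_{x,j}(\omega)=\pi_x(\omega)^{h^j}$, the element $\pi_x(\omega)$ is a root of
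$$Q^*(Z)=Q(Z,Z^h,\dots,Z^{h^{r-1}}).$$
By uniqueness of base-$h$ expansions, $Q^*$ is nonzero. Its degree is less than $K$. Finally, $x\mapsto\pi_x(\omega)$ is injective, because $\omega$ has degree $n$ over $\mathbb F_2$. ∎

### 3.2 Monotone computation with small sets

Let $\mathbb G$ be the field with $D^5$ elements. For $z\in\mathbb G$, define the $\mathbb F_2$-linear map $e_z(x)=\pi_x(z)$. Two distinct vectors collide under fewer than $n$ of these maps. Since $nK^4<D^5$, we have:

> $(*)$ If $P\subseteq\mathbb F_2^n$ and $|P|\le K^2$, then some $e_z$ is injective on $P$.

Let $\mathcal H$ be the indexed family of $\mathbb F_2$-linear maps consisting of

- the maps $e_z$, for $z\in\mathbb G$;
- the maps $H_y$, for $y\in\mathbb F_q$;
- for each clause of $\varphi$, the projection onto its variables.

Write $V_f$ for the codomain of $f\in\mathcal H$. Then $|\mathcal H|\le2D^5$ and $|V_f|\le D^5$.

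An *atom* is a pair $(f,u)$ with $f\in\mathcal H$ and $u\in V_f$. A vector $x$ *satisfies* it if $f(x)=u$. The **table** of a set $P\subseteq\mathbb F_2^n$ has one bit for each ordered pair of atoms:
$$T_P(\alpha,\beta)=1\iff\text{some }x\in P\text{ satisfies both }\alpha\text{ and }\beta .$$
A table has at most $4D^{20}$ entries. We need two monotone operations on tables.

**Sums.** Let $P+P'=\{x+x':x\in P,\ x'\in P'\}$. Linearity gives
$$T_{P+P'}\bigl((f,u),(g,v)\bigr)=\bigvee_{u'\in V_f,\;v'\in V_g}\Bigl[T_P\bigl((f,u'),(g,v')\bigr)\wedge T_{P'}\bigl((f,u+u'),(g,v+v')\bigr)\Bigr].\tag{3}$$

**Filters.** Let $\mathcal F\subseteq\mathcal H$, and let $A_f\subseteq V_f$ for each $f\in\mathcal F$. Define
$$P^*=\{x\in P: f(x)\in A_f\text{ for all }f\in\mathcal F\}.$$

**Lemma 7.** If $|P|\le K^2$, then for all atoms $\alpha,\beta$,
$$\begin{aligned}
T_{P^*}(\alpha,\beta)=\bigwedge_{z\in\mathbb G}\ \bigvee_{v\in\mathbb G}\Bigl[\;&T_P\bigl((e_z,v),\alpha\bigr)\wedge T_P\bigl((e_z,v),\beta\bigr)\\
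&\wedge\bigwedge_{f\in\mathcal F}\ \bigvee_{u\in V_f}\Bigl(\mathbf 1[u\in A_f]\wedge T_P\bigl((e_z,v),(f,u)\bigr)\Bigr)\Bigr].
\end{aligned}\tag{4}$$

*Proof.* Suppose that $x\in P^*$ satisfies $\alpha$ and $\beta$. For each $z$, the choices $v=e_z(x)$ and $u=f(x)$ make the bracket true.

Conversely, suppose that the right side is 1. By $(*)$, choose $z$ with $e_z$ injective on $P$, and choose $v$ that makes the bracket true. Every true table entry in that bracket is witnessed by a vector of $P$ on which $e_z$ equals $v$. There is only one such vector, say $x$. So this same $x$ satisfies $\alpha$ and $\beta$, and has $f(x)\in A_f$ for every $f\in\mathcal F$. Hence $T_{P^*}(\alpha,\beta)=1$. ∎

Formula (4) is monotone in the table entries and in the bits $\mathbf 1[u\in A_f]$.

### 3.3 Proof of Proposition 5

Take a balanced binary tree with leaves $1,\dots,n$. Given an input $S\subseteq U$, associate a subset of $\mathbb F_2^n$ with each vertex of the tree. At leaf $i$, the set $P_i$ consists of the zero vector and the $i$-th unit vector. At an internal vertex $I$ with children $I',I''$, put
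$$P_I=(P_{I'}+P_{I''})\cap\mathcal L(S).$$

**Construction.** The leaf tables are constants. At each internal vertex the circuit applies (3) and then (4). In (4) it takes $\mathcal F=\{H_y:y\in\mathbb F_q\}$ and every $A_f=S$, so the bits $\mathbf 1[u\in A_f]$ are the circuit's inputs.

The circuit then applies (4) once more to the root table. This time $\mathcal F$ consists of the clause projections, and $A_f$ is the set of local assignments that satisfy the clause. The output is the OR of all entries of the resulting table.

**Correctness.** Suppose that $|S|<K$. By Lemma 6, every $P_I$ has at most $K$ elements. Hence every set to which a filter is applied has at most $K^2$ elements. By (3), Lemma 7 and induction up the tree, every table is computed exactly. Therefore
$$\text{for }|S|<K:\qquad S\text{ is accepted}\iff P_{\rm root}\text{ contains a satisfying assignment of }\varphi.\tag{5}$$
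This proves the claim for unsatisfiable $\varphi$.

Now let $x$ satisfy $\varphi$. Let $x^I$ agree with $x$ on the leaves below $I$ and be zero elsewhere. Put
$$W=\{H_y(x^I): I\text{ internal},\ y\in\mathbb F_q\}.$$
Then $0<|W|\le nq\le k<K$. Each internal $I$ has $x^I\in\mathcal L(W)$ and $x^I=x^{I'}+x^{I''}$. So on input $W$, induction gives $x^I\in P_I$ for all $I$. By (5), $W$ is accepted.

**Removing constants.** Replace the constant 1 by the OR of all inputs, and the constant 0 by their AND. This changes nothing for $\emptyset\ne S\ne U$, and the new circuit rejects $\emptyset$. Both claims are preserved.

**Size.** There are at most $2n$ table operations. Each computes $O(D^{20})$ entries, using $O(D^{20})$ binary gates per entry and depth $O(\log D)$. The total size is $O(nD^{40})\le D^{50}$, and the depth is $O(\log^2D)$. The fields have polynomial size and can be built by exhaustive search. The leaf tables are computed by repeated squaring modulo $E$ and polynomial evaluation. So the construction takes polynomial time. ∎

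## 4. Making the gap almost linear and robust

Let $X=U^t$, so that $|X|=M$. A *$j$-line* is a set of $D$ points of $X$ obtained by fixing all coordinates except the $j$-th. We identify it with $U$ through that coordinate.

Define a circuit $C$ with $M$ inputs and $M$ outputs. It has nodes $[p,j]$ for $p\in X$ and $0\le j\le t$. The nodes $[p,0]$ are the inputs and the nodes $[p,t]$ are the outputs. For each $1\le j\le t$ and each $j$-line $\ell$:

- add a replica $C_\ell$ of the gates of $C_0$, reading the nodes $[p,j-1]$ for $p\in\ell$;
- for each $p\in\ell$, let $[p,j]$ copy the output of $C_\ell$.

The size of $C$ is at most $(t+1)M+tMD^{49}\le M^{1+\delta}$. Its depth is $O(\log^2M)$.

**Lemma 8.**

- (a) If $\varphi$ is satisfiable, some input of weight at most $M^{2\delta}$ makes all outputs 1. Moreover, each output has a certificate of size at most $M^{3\delta}$.
- (b) If $\varphi$ is unsatisfiable, every input that makes some output 1 has weight at least $M^{1-\delta}$.
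- (c) Suppose that $\varphi$ is unsatisfiable, and let $F$ be any set of fewer than $M^{1-2\delta}$ nodes. Then there are a closed set $\Lambda\supseteq F$ and a set $Z\subseteq X$ with $|Z|\le M/2$ such that, for all $p$ and $j$,
$$[p,j]\in\Lambda\iff p\in Z.$$

*Proof.* (a) Let $C_0$ accept $W$, where $|W|\le k$. On input $W^t$, induction on $j$ shows that $[p,j]=1$ whenever $p_{j+1},\dots,p_t\in W$. So all outputs are 1, and $|W^t|\le k^t=M^{2\delta}$.

To certify $[p,j]$ for $j\ge1$, let $\ell$ be the $j$-line through $p$. Take $[p,j]$ itself, the gates of $C_\ell$ that are true on input $W$, and certificates for the nodes $[p',j-1]$ with $p'\in\ell$ and $p'_j\in W$. The sizes obey $c_0=1$ and $c_j\le D^{50}+kc_{j-1}$. Hence $c_t\le2D^{50}k^t\le M^{3\delta}$.

(b) The node $[p,j]$ depends only on inputs that agree with $p$ in coordinates $j+1,\dots,t$. We claim that if it equals 1, then at least $K^j$ of those inputs are 1. This is clear for $j=0$.

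For $j\ge1$, Proposition 5 shows that at least $K$ of the nodes $[p',j-1]$, with $p'$ on the $j$-line through $p$, equal 1. These points differ in coordinate $j$, so the corresponding sets of inputs are disjoint. The claim follows by induction, and $K^t=M^{1-\delta}$.

(c) Form $S\subseteq X$ as follows. Include $p$ whenever $F$ contains some $[p,j]$. Include the whole line $\ell$ whenever $F$ contains a gate of $C_\ell$. Then $|S|\le D|F|<K^t$.

Identify $U$ with $\{1,\dots,D\}\subset\mathbb R$. Since $|S|<K^t$, some nonzero real polynomial in $t$ variables, with all individual degrees less than $K$, vanishes on $S$. Let $Z\supseteq S$ be its zero set in $X$. The Schwartz–Zippel lemma gives
$$|Z|/M\le tK/D=t/q\le1/2.$$
The restriction of the polynomial to a line has degree less than $K$. Therefore
$$|Z\cap\ell|\ge K\ \Longrightarrow\ \ell\subseteq Z.\tag{6}$$

Let $\Lambda$ consist of the nodes $[p,j]$ with $p\in Z$, together with the gates of each $C_\ell$ that are true when $C_\ell$ is evaluated on $Z\cap\ell$.

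The closure condition holds at the gates of each $C_\ell$ by definition. If the output of $C_\ell$ is in $\Lambda$, then $|Z\cap\ell|\ge K$ by Proposition 5. By (6), $\ell\subseteq Z$, so every node that copies this output is in $\Lambda$. Thus $\Lambda$ is closed.

Finally, $F\subseteq\Lambda$. A node $[p,j]\in F$ has $p\in Z$. If $F$ contains a gate of $C_\ell$, then $\ell\subseteq Z$, and every gate of $C_\ell$ is true on the all-ones input. ∎

**Proof of Theorem 1.** Designate any one output of $C$ as the output. Lemma 8(a) and (b) give (2). ∎

We also need a cyclic version of $C$. Form a network $\mathcal N$ by turning each input $[p,0]$ into a gate that copies $[p,t]$. Every node is now a gate, and no node is its own predecessor.

Closed sets of $\mathcal N$ are defined as before. The *closure* of a set is its least closed superset. It is obtained by repeatedly adding gates whose AND or OR condition is met. Call a set a **seed set** if its closure is all of $\mathcal N$, and let $\sigma$ be the least size of a seed set.

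**Lemma 9.** If $\varphi$ is satisfiable, then $\sigma\le M^{2\delta}$. Otherwise $\sigma\ge M^{1-2\delta}$.

*Proof.* In the first case, take the input set from Lemma 8(a). Its closure contains every $[p,t]$, hence every $[p,0]$, hence every node.

In the second case, let $|F|<M^{1-2\delta}$ and take $\Lambda\supseteq F$ from Lemma 8(c). Since $[p,t]\in\Lambda$ implies $[p,0]\in\Lambda$, the set $\Lambda$ is closed in $\mathcal N$. It is a proper subset because $Z\ne X$. So $F$ is not a seed set. ∎

## 5. Horn formulas and target sets

### Proof of Theorem 3

Introduce a variable $\xi_g$ for each node of the acyclic circuit $C$, meaning "$g$ has value 0". Use the following Horn clauses. The gate clauses are the Boolean form of (1).

- For each input $g$: the clause $\xi_g$.
- For each gate $g=a\vee b$: the clause $\xi_a\wedge\xi_b\to\xi_g$.
- For each gate $g=a\wedge b$: the clauses $\xi_a\to\xi_g$ and $\xi_b\to\xi_g$.
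- For each output $g$: the additional clause $\neg\xi_g$.

If $\varphi$ is satisfiable, evaluate $C$ on the input from Lemma 8(a). Only the clauses of true inputs are violated, and there are at most $M^{2\delta}$ of these.

Suppose that $\varphi$ is unsatisfiable and that an assignment violates fewer than $M^{1-2\delta}$ clauses. Let $F$ be the set of nodes with a violated input clause or gate clause. Take $\Lambda$ from Lemma 8(c).

Every node $g$ with $\xi_g$ false lies in $\Lambda$, by induction in topological order. Indeed, such an input is in $F$. Such a gate is either in $F$, or its clauses force $\xi$ to be false at one predecessor (OR) or both (AND), and then closedness applies.

At least $M/2$ outputs lie outside $\Lambda$, and each violates its clause $\neg\xi_g$. Since $M/2\ge M^{1-2\delta}$, this is a contradiction. So (2) holds. ∎

### Proof of Theorem 2

We use standard one-way gadgets and hub vertices, as in [Ch].

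**(a)** Give the AND nodes of $\mathcal N$ threshold 2 and the OR nodes threshold 1. For each node $g$ with $f$ outgoing wires, add a directed path of relays
$$g\to g^{(1)}\to\dots\to g^{(\max(f,1))},$$
each with threshold 1. Move the tail of the $i$-th outgoing wire of $g$ to $g^{(i)}$.

Next, replace each arc $u\to v$ by four new vertices $s_1,s_2,s_3,s_4$, with thresholds $1,1,1,2$, and the undirected edges
$$us_1,\quad s_1s_2,\quad s_1s_3,\quad s_2s_4,\quad s_3s_4,\quad s_4v.$$
The resulting graph $G$ has $\Theta(|\mathcal N|)$ vertices, all of degree between one and three. Every vertex of threshold 2 has degree three.

We show that the optimum in $G$ is exactly $\sigma$. Say that a node $g$ of $\mathcal N$ *owns* itself, its relays, and the gadget vertices on arcs leaving $g$ or its relays. Activating $g$ activates everything it owns. Hence a seed set of $\mathcal N$ is a target set of $G$.

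Conversely, let $\Lambda$ be closed in $\mathcal N$, and let $\widehat\Lambda$ be the set of vertices owned by its members. The only edges between vertices with different owners have the form $s_4g$, one for each wire entering a node $g$ of $\mathcal N$.

- A vertex $s_4\notin\widehat\Lambda$ has threshold 2 and at most one neighbour in $\widehat\Lambda$.
- A node $g\notin\Lambda$ has fewer neighbours in $\widehat\Lambda$ than its threshold, because $\Lambda$ is closed.

So activation cannot leave $\widehat\Lambda$. Taking $\Lambda$ to be the closure of the owners of a target set shows that those owners form a seed set. Lemma 9 now gives (2).

**(b), (c)** Add $c=O(1)$ new vertices, called hubs. Join each old vertex to some of the hubs, and raise its threshold by its number of new edges. Once all hubs are active, the process on the old vertices is the original one. So, whatever the hubs' thresholds are, the new optimum lies between $\sigma$ and $\sigma+c$.

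For (b), use $\rho-1$ hubs, and join a vertex of threshold $\tau$ to $\rho-\tau$ of them.

For (c), use two hubs, and join a vertex of degree $\Delta$ and threshold $\tau$ to $\Delta-2\tau+1\in\{0,1,2\}$ of them. Its degree becomes $2(\Delta-\tau)+1$ and its threshold becomes $\Delta-\tau+1$. This is the majority threshold under both the strict and the non-strict convention. ∎

## 6. Linear classifiers

We write each example as the set of its features that equal 1.

### Proof of Theorem 4(a)

We impose a strict form of (1) on the cyclic network $\mathcal N$. Strictness prevents a cycle of gates from justifying itself.

Each node $g$ has three features $g_1,g_2,\bar g$. It contributes the following examples, for all $i,j\in\{1,2\}$.

| Gate | Positive examples | Negative example |
|---|---|---|
| $g=a\vee b$ | $\{a_i,b_j,\bar g\}$ | $\{g_1,g_2,\bar g\}$ |
| $g=a\wedge b$ | $\{a_i,\bar g\}$ and $\{b_j,\bar g\}$ | $\{g_1,\bar g\}$ |

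Recall that $g\notin\{a,b\}$, and that $a\ne b$ at OR gates. We have $d=3|\mathcal N|$ and $3|\mathcal N|\le m\le5|\mathcal N|$.

*Some decision list makes at most $4\sigma$ errors.* Order the nodes with a minimum seed set first, followed by the others in an order in which they enter the closure. For each node $g$ in turn, append the rules
$$(\bar g,-),\quad(g_1,+),\quad(g_2,+).$$
The negative example of $g$ is decided by $\bar g$, so it is labelled correctly. If $g$ is not a seed, each of its positive examples contains a feature $a_i$ or $b_j$ of an earlier node. The only negative rule that applies to this example is the later rule for $\bar g$, so it too is labelled correctly. Each seed causes at most four errors.

*Every halfspace makes at least $\sigma$ errors.* Fix a halfspace with weights $w$, and let $F$ be the set of nodes that contribute a misclassified example. Put $\mu_g=\min(w_{g_1},w_{g_2})$.

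For $g\notin F$, each positive example of $g$ has greater total weight than its negative example. Choosing $i$ and $j$ to attain the minima gives
$$2\mu_g<\mu_a+\mu_b\quad\text{if }g=a\vee b,\qquad\qquad \mu_g<\mu_a,\ \ \mu_g<\mu_b\quad\text{if }g=a\wedge b.\tag{7}$$

Suppose that $F$ is not a seed set, and choose $g$ outside its closure with $\mu_g$ largest. By (7), one predecessor (OR) or both predecessors (AND) have a larger value of $\mu$, and so lie in the closure. Then $g$ lies in the closure too, a contradiction. Hence the number of errors is at least $|F|\ge\sigma$.

Lemma 9 now gives the bounds in (2). ∎

### Proof of Theorem 4(b)

Use the acyclic circuit $C$ with one designated output $o$. Following [MR], we enforce (1) up to a small slack and force the output to be large compared with that slack.

The features are $z$, the eight features $y_1,\dots,y_4,y'_1,\dots,y'_4$, and five features $g_1,\dots,g_4,\bar g$ for each node $g$. In the table, $i$ ranges over $1,\dots,4$.

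| Source | Positive examples | Negative examples |
|---|---|---|
| Scale | $\{z\}$ and $\{y_i,y'_i\}$ | $\emptyset$ and $\{z,y_i\}$ |
| Output | | $\{y'_1,\dots,y'_4,\bar o\}$ |
| $g=a\vee b$ | $\{z,\bar g,g_i\}$ | $\{g_1,\dots,g_4,\bar a,\bar b\}$ |
| $g=a\wedge b$ | $\{z,\bar g,g_i\}$ | $\{g_1,\dots,g_4,\bar a\}$ and $\{g_1,\dots,g_4,\bar b\}$ |

Both $m$ and $d$ are $\Theta(|C|)$ and at least $M$.

*A certificate $\Gamma$ for $o$ gives a consistent list with $5|\Gamma|+9$ rules.* Go through $\Gamma$ in topological order, predecessors first. For each $g$, append
$$(g_1,+),\ \dots,\ (g_4,+),\ (\bar g,-).$$
Then append the four rules $(y'_i,+)$, the four rules $(y_i,-)$, and the rule $(z,+)$. The default label is negative.

The scale and output examples are labelled correctly by inspection. The example $\{z,\bar g,g_i\}$ is decided by $g_i$ if $g\in\Gamma$, and by $z$ otherwise, so it is labelled positive. Now consider a negative example of a gate $g$. If $g\in\Gamma$, it is decided by the negative rule of a predecessor in $\Gamma$. If $g\notin\Gamma$, no positive rule applies to it. So the list is consistent.

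The set of all nodes is a certificate, so a consistent list always exists. If $\varphi$ is satisfiable, Lemma 8(a) gives one with $O(M^{3\delta})$ rules.

*A consistent halfspace gives a certificate.* Let $\langle w,x\rangle>\theta$ be consistent, and put $\eta=w_z$. The examples $\emptyset$ and $\{z\}$ give $0\le\theta<\eta$. The other scale examples give
$$\eta+w_{y_i}\le\theta<w_{y_i}+w_{y'_i},$$
so $w_{y'_i}>\eta$. The output example then gives $w_{\bar o}<-3\eta$.

Let $\Gamma=\{g:w_{\bar g}<-3\eta\}$, which contains $o$. For a gate $g\in\Gamma$, the positive examples give
$$w_{g_i}>\theta-\eta-w_{\bar g}>2\eta\qquad(i=1,\dots,4).$$
If $g=a\vee b$, its negative example gives $w_{\bar a}+w_{\bar b}<-7\eta$, so $a$ or $b$ lies in $\Gamma$. If $g=a\wedge b$, both $w_{\bar a}$ and $w_{\bar b}$ are below $-7\eta$, so both predecessors lie in $\Gamma$.

Thus $\Gamma$ is a certificate for $o$, and $w$ has at least $|\Gamma|$ nonzero entries. If $\varphi$ is unsatisfiable, Lemma 8(b) gives $|\Gamma|\ge M^{1-\delta}$. This proves the bounds in (2). ∎

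## 7. Consequences and limits

**Occam algorithms.** Suppose that $m$ examples are consistent with a decision list of length $s$. By Theorem 4(b), unless P = NP, no polynomial-time algorithm always finds a consistent halfspace with at most $(s\log d)^cm^{1-\gamma}$ nonzero weights, for any constants $c,\gamma>0$. This rules out learning decision lists attribute-efficiently by finding sparse consistent halfspaces. It does not rule out learners that use other hypotheses.

**Training a ReLU.** Theorem 4 of [MR] maps a monotone circuit with $s$ wires and depth $\ell$ to $O(s)$ samples in dimension $O(s)$. The least squared error of a bias-free ReLU on these samples is the MMSA optimum divided by $(10s)^{2\ell+2}$. The numbers have $O(\ell\log s)$ bits, so the reduction is polynomial at any depth. Our Theorem 1 therefore raises their almost-polynomial hardness factor to $m^{1-\varepsilon}$ for $m$ samples.

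**Limits.** Our circuits reuse gates and have growing depth. The proof does not give polynomial hardness for monotone formulas, constant-depth MMSA or Label Cover. At fixed depth a full gap is impossible unless P = NP, by the algorithms of [CMV].
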